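# Soliton resolution and multisoliton stability in $H^1$ for the modified Camassa–Holm equation on a constant background

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the modified Camassa–Holm equation for positive momenta $m$ with $m-k\in H^1(\mathbb R)$. We prove that every solution either tends to infinity in $L^\infty$, or is global and resolves into smooth solitary waves. No smallness, weight or genericity condition is imposed, and there may be infinitely many solitary waves. We also prove that, for every $N$, the smooth $N$-solitons are orbitally stable for all time and asymptotically stable under $H^1$ perturbations.

## 1. Introduction

Fix $k>0$ and consider
$$m_t+\big((u^2-u_x^2)m\big)_x=0,\qquad u=\tfrac12e^{-|x|}*m, \tag{1.1}$$
in $X_k=\{m\in k+H^1(\mathbb R):m>0\}$. A *solution* is a function $m\in C([0,T);X_k)$ satisfying (1.1) in distributions. For $3k^2<c<9k^2$ there is a smooth solitary wave $\mu_c(x-ct)$, unique up to translation [DLL1].

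### Previous results

- Deng, Lafortune and Liu [DLL1] proved that $\mu_c$ is orbitally stable in $X_k$ up to the maximal time of existence. Local well-posedness in $X_k$ is assumed there.
- The same authors proved stability of 2-solitons under $H^2$ perturbations of $m$ [DLL2].
- Long-time asymptotics were obtained by Riemann–Hilbert methods by Boutet de Monvel, Karpenko and Shepelsky [BKS] and, with solitons, by Yang, Tian and Li [YTL]. These require weighted decay of the data.

There are also results for related equations. For (1.1) with an added linear dispersion term on zero background, Lu, Tang and Tian [LTT] proved orbital stability of $N$-solitons for $u\in H^{N+1}$. For the Camassa–Holm equation, Chen, Lan, Liu and Wang [CLLW] proved asymptotic stability of smooth solitons and multisolitons.

To my knowledge, neither asymptotic stability under unweighted perturbations nor $H^1$ stability of $N$-solitons with $N\ge2$ was known for (1.1).

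### New results

Given $m_0\in X_k$, consider the self-adjoint operator in $L^2(m_0\,dx)$ with quadratic form
$$\int|\psi'-\tfrac12\psi|^2\,\frac{dx}{m_0},\qquad \psi\in H^1. \tag{1.2}$$
As shown in Section 3, its spectrum consists of $[1/(4k^2),\infty)$ and simple eigenvalues $0<\zeta_1<\zeta_2<\cdots$ below $1/(4k^2)$. Let $N_0\in\{0,1,\dots,\infty\}$ be their number, and put
$$c_j=k^2+\frac1{2\zeta_j}>3k^2 .$$

**Theorem 1 (soliton resolution).** Every $m_0\in X_k$ generates a unique maximal solution $m\in C([0,T);X_k)$. If $c_1>9k^2$, then $T<\infty$. In all cases, exactly one of the following holds.

**(A)** $\|m(t)\|_{L^\infty}\to\infty$ as $t\uparrow T\le\infty$.

**(B)** $T=\infty$, every $c_j$ is less than $9k^2$, and there are functions $x_j(t)=c_jt+O(t^{2/3})$ such that the remainders
$$\Delta_J(t,x)=m(t,x)-k-\sum_{j\le J}\big(\mu_{c_j}(x-x_j(t))-k\big)$$
have the following properties as $t\to\infty$.

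1. If $N_0<\infty$, then $\|\Delta_{N_0}(t)\|_{L^\infty(\mathbb R)}\to0$. For every $J<N_0$,
$$\limsup_{t\to\infty}\|\Delta_J(t)\|_{L^\infty(\mathbb R)}\le\max\mu_{c_{J+1}}-k .$$
If $N_0=\infty$, this bound tends to $0$ as $J\to\infty$.
2. If $c>3k^2$ is not one of the $c_j$ and $J=\#\{j:c_j>c\}$, then $\|\Delta_J(t)\|_{H^1(x>ct)}\to0$.
3. If $c<3k^2/4$, then $\|m(t)-k\|_{H^1(x<ct)}\to0$.

The interval $[3k^2/4,3k^2]$ omitted in (2) and (3) is the range of the linear group velocity. The theorem gives no decay rate, and for general data with $c_1<9k^2$ it does not say which alternative occurs. Near multisolitons the second theorem does.

Fix $9k^2>\bar c_1>\dots>\bar c_N>3k^2$, and define $\beta_j,d_j>0$ by
$$4\beta_j^2=\frac{\bar c_j-3k^2}{\bar c_j-k^2},\qquad e^{2\beta_jd_j}=\frac{1+2\beta_j}{1-2\beta_j}.$$
For $a\in\mathbb R^N$ put
$$\tau_a(y)=\sum_{S\subset\{1,\dots,N\}}\gamma_S\,e^{-2\sum_{j\in S}\beta_j(y-a_j)},\qquad \gamma_S=\prod_{\substack{i,j\in S\\ i<j}}\Big(\frac{\beta_i-\beta_j}{\beta_i+\beta_j}\Big)^2 .$$
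The smooth $N$-soliton profiles (see [Ma]) are given parametrically by
$$x=y+2\log\frac{\tau_{a+d}(y)}{\tau_a(y)},\qquad m=\frac{k}{dx/dy}.$$
Let $\mathcal M$ be the set of these profiles as $a$ ranges over $\mathbb R^N$. It is invariant under translations. For $N=1$ it consists of the translates of $\mu_{\bar c_1}$.

**Theorem 2 (stability of multisolitons).** Let $N,n\ge1$ be integers and let $0<\varepsilon<(\bar c_N-3k^2)/2$. There is $\delta>0$ such that, if $m_0\in X_k$ and $\operatorname{dist}_{H^n}(m_0,\mathcal M)<\delta$, then:

(a) $T=\infty$ and $\sup_{t\ge0}\operatorname{dist}_{H^n}(m(t),\mathcal M)<\varepsilon$.

(b) Alternative (B) holds, $N_0\ge N$, $|c_j-\bar c_j|<\varepsilon$ for $j\le N$, and
$$\|\Delta_N(t)\|_{H^1(x>(3k^2+\varepsilon)t)}\to0 .$$

For $N=n=1$, part (a) is the stability theorem of [DLL1], now with local and global existence proved. The case $N=n=2$ is the setting of [DLL2]. Here $n=1$ is allowed for every $N$, and $\delta$ does not depend on the positions of the solitons.

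**Corollary 3.** If $m_0\in X_k$ and $m_0\ge\Lambda k$ on an interval of length $l$, where $\Lambda>(4+16\pi^2/l^2)^{1/2}$, then $T<\infty$.

*Proof.* Test (1.2) with the first Dirichlet eigenfunction of the interval. This gives $\zeta_1\le(\pi^2/l^2+\frac14)/(\Lambda k)^2<1/(16k^2)$, so $c_1>9k^2$. ∎

The corollary applies to some data with $m_0-k\in C_c^\infty$. Hence the global existence statement of [YFL], in the form quoted in [DLL1, Proposition 2.2], needs an additional hypothesis. We do not use it.

### Method

We use the reciprocal and Miura transformations known for this equation [Ma, KLOQ]. They turn (1.1) into a flow generated by the diagonal Green function of a Schrödinger operator with an $L^2$ potential. Up to scaling and translation, this is the $H_\kappa$ flow of Killip and Vişan [KV1].

Classical inverse scattering is not available for such potentials. Its replacement is Proposition 4.1, which shows that every long-time weak limit, in every moving frame, is reflectionless. This is a dynamical analogue of Remling's theorem for spatial shifts [R1]. Kotani [Ko] has a result of this type for KdV with special initial data; see also [R2]. Our proof is a direct argument with subharmonic functions.

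The scaling $m(t,x)=k\tilde m(k^2t,x)$ reduces everything to **$k=1$**, which we assume from now on.

## 2. The equation in the mass coordinate

**Lemma 2.1.** Let $a=a_0+b$, with $a_0>0$ constant and $b\in L^2$ real. Then $a\pm\partial:H^1\to L^2$ is invertible. The norm of the inverse is bounded in terms of $a_0$, $1/a_0$ and $\|b\|_2$.

*Proof.* By Cauchy–Schwarz, $\exp(-\int_y^{y'}a)\le Ce^{-a_0(y'-y)/2}$ for $y<y'$. So the integrating-factor formula maps $L^2$ into $L^2\cap L^\infty$, and the equation then bounds the derivative. Nonzero homogeneous solutions are unbounded. ∎

For $r=1+\rho\in1+H^1$, not necessarily positive, define
$$p_+(y)=\int_y^\infty e^{-\int_y^{y'}r}\,dy',\qquad p_-(y)=\int_{-\infty}^ye^{-\int_{y'}^yr}\,dy',\qquad q=\mathsf M(r)=\frac{r^2-1}4+\frac{r'}2 .$$
Then $(r\mp\partial)p_\pm=1$. By Lemma 2.1 and differentiation, $r\mapsto p_\pm-1\in H^n$ is bounded and Lipschitz on bounded subsets of $1+H^{n-1}$. Also
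$$\big(\partial+\tfrac12(r_1+r_2)\big)(r_1-r_2)=2\big(\mathsf M(r_1)-\mathsf M(r_2)\big). \tag{2.1}$$
So $\mathsf M:1+H^n\to H^{n-1}$ is injective, and bi-Lipschitz on bounded sets.

Consider the evolution equation
$$r_t=p_+-p_- . \tag{2.2}$$
It is a locally Lipschitz ODE in $1+H^n$ for each $n\ge1$. Using $p_\pm'=\pm(rp_\pm-1)$, one checks that
$$r_t=(p_+p_-)_y,\qquad(\rho^2)_t=2(p_++p_--p_+p_-)_y,\qquad q_t=(p_+)_y,\qquad e_t+\mathcal F_y=0, \tag{2.3}$$
where
$$e=\rho_y^2+\tfrac14(2\rho+\rho^2)^2,\qquad\mathcal F=-2\rho^2-(2\rho+\rho^2)(p_++p_--2).$$
Thus $\|\rho\|_2$ and $\int e=4\|q\|_2^2$ are conserved. Hence (2.2) is globally well posed in $1+H^1$, with $\rho$ and $p_\pm-1$ bounded in $H^1$ uniformly in time. By induction on $n$, it is globally well posed in $1+H^n$.

For positive $f\in1+H^n$ define $f^*\in1+H^n$ by
$$f^*\Big(\int_0^yf\Big)=\frac1{f(y)} .$$
Then $f^{**}=f$.

**Lemma 2.2.** Let $f_\ell,g_1,\dots,g_K\in1+H^n$ be positive, and put $X_\ell(y)=\int_0^yf_\ell$. Let $I_\ell$ be $\mathbb R$ or a half-line. Let $b_1^\ell,\dots,b_K^\ell\in I_\ell$ be points whose distances from each other and from $\partial I_\ell$ tend to infinity. If
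$$\Big\|f_\ell-1-\sum_i(g_i-1)(\cdot-b_i^\ell)\Big\|_{H^n(I_\ell)}\to0,$$
then
$$\Big\|f_\ell^*-1-\sum_i(g_i^*-1)\big(\cdot-X_\ell(b_i^\ell)\big)\Big\|_{H^n(X_\ell(I_\ell))}\to0 .$$
In particular, $f\mapsto f^*$ is continuous.

*Proof.* For large $\ell$, the functions $f_\ell$ and $1/f_\ell$ are uniformly bounded on $I_\ell$. The chain rule gives $(\partial^hf_\ell^*)\circ X_\ell=(f_\ell^{-1}\partial)^h(1/f_\ell)$. Therefore
$$\|f_\ell^*-1\|_{H^n(X_\ell(I))}\le C\|f_\ell-1\|_{H^n(I)}$$
for intervals $I\subset I_\ell$. So the region outside the windows $|y-b_i^\ell|\le A$ contributes arbitrarily little when $A$ and $\ell$ are large.

In each window, $f_\ell(\cdot+b_i^\ell)\to g_i$ in $H^n$, and $X_\ell(\cdot+b_i^\ell)-X_\ell(b_i^\ell)\to\int_0^\cdot g_i$ in $C^1$. The composition of an $L^2$ function with uniformly bi-Lipschitz, uniformly convergent maps converges in $L^2$. The chain rule therefore gives $H^n$ convergence in the windows. ∎

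**Proposition 2.3.** Let $m_0\in X_1$, let $r$ solve (2.2) with $r(0)=m_0^*$, and let $T$ be the first positive time at which $r$ has a zero ($T=\infty$ if there is none). Define $X$ by
$$dX=r\,dy+p_+p_-\,dt,\qquad X(0,0)=0 .$$
Then $m(t,X(t,y))=1/r(t,y)$, for $0\le t<T$, is the unique maximal solution of (1.1). If $T<\infty$, then $\|m(t)\|_\infty\to\infty$ as $t\uparrow T$.

*Proof.* The form defining $X$ is closed by (2.3). We have $m(t)=r(t)^*(\cdot-X(t,0))$, which is continuous in $X_1$. Since $m\,dx=dy$ at fixed time,
$$(u+u_x)(x)=\int_x^\infty e^{x-x'}m(x')\,dx'=p_+(y),$$
and likewise $u-u_x=p_-$. So the inverse $Y(t,\cdot)$ of $X(t,\cdot)$ satisfies
$$dY=m\,dx-(u^2-u_x^2)m\,dt .$$
The closedness of this form is (1.1).

Conversely, a solution of (1.1) defines a $C^1$ function $Y$ by this formula, with $Y(0,0)=0$. Reversing the computation gives a positive solution of (2.2), continuous in $1+H^1$, with initial value $m_0^*$. This proves uniqueness and maximality. Finally, $\|m(t)\|_\infty=1/\inf r(t)$. ∎

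**Solitary waves.** For $0<\beta<\frac12$ put $s=\sqrt{1-4\beta^2}$, $v=2/s^2$, and
$$Q_\beta=-2\beta^2\operatorname{sech}^2\beta y,\qquad R_\beta=1-\frac{4\beta^2\operatorname{sech}^2\beta y}{1-2\beta\tanh\beta y}=1-\frac{8\beta^2}{1+s\cosh(2\beta y-\operatorname{artanh}2\beta)} .$$
Direct computation gives $\mathsf M(R_\beta)=Q_\beta$ and $p_+=1-vQ_\beta$. Hence
$$(\partial+R_\beta)(p_+-p_-)=2p_+'=(\partial+R_\beta)(-vR_\beta'),$$
so $R_\beta(y-vt)$ solves (2.2). Moreover
$$\min R_\beta=2s-1, \tag{2.4}$$
which has the sign of $9-c$, where $c=1+v$.

For this solution $p_+p_-=c-vR_\beta$, so $X=ct+\int_0^{y-vt}R_\beta$. When $c<9$, Proposition 2.3 gives the solitary wave $R_\beta^*(x-ct)$. We fix the translate of $\mu_c$ by $\mu_c=R_\beta^*$.

**Lemma 2.4.** Let $W\in C^1([0,\infty)\times\mathbb R)$ satisfy $\|W_t(t,\cdot)\|_2+\|W_y(t,\cdot)\|_2\le K$ for all $t$. Then
$$|W(t,y)-W(0,0)|\le3K\sqrt{t+|y|}.$$

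*Proof.* By averaging, some $y_0\in[0,t]$ satisfies $\int_0^t|W_t(t',y_0)|\,dt'\le K\sqrt t$. Integrate along the path $(0,0)\to(0,y_0)\to(t,y_0)\to(t,y)$, using Cauchy–Schwarz on the two spatial segments. ∎

In particular,
$$X(t,y)=y+t+O\big(\sqrt{t+|y|}\big). \tag{2.5}$$

## 3. The Lax pair

For real $V\in L^2$ let $L_V=-\partial^2+V$. Its essential spectrum is $[0,\infty)$. Its negative eigenvalues are simple, and the corresponding eigenfunctions and their derivatives decay exponentially.

Let $G_V(y;z)$ be the diagonal of the kernel of $(L_V-z)^{-1}$. It is a Herglotz function of $z$, that is, a holomorphic map of $\mathbb C^+$ into itself. We use three facts.

**(G1)** If $V_\ell\rightharpoonup V$ in $L^2$, then $L_{V_\ell}\to L_V$ in the strong resolvent sense, and $G_{V_\ell}(y;z)\to G_V(y;z)$ for $z\in\mathbb C^+$.

Indeed, the resolvents are uniformly bounded from $H^{-1}$ to $H^1$, and multiplication by a fixed $H^1$ function is compact from $L^2$ to $H^{-1}$. The resolvent identity therefore gives strong convergence of the resolvents as maps $H^{-1}\to H^1$.

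**(G2)** For fixed $z\in\mathbb C^+$, uniformly for $\|V\|_2\le K$,
$$C^{-1}\le|G_V|\le C,\qquad\|1/G_V(\cdot;z)+2i\sqrt z\|_2\le C .$$

The first bound follows from (G1), weak compactness and translation invariance. The resolvent kernel is bounded, so the resolvent identity gives $|G_V-i/(2\sqrt z)|\le Ce^{-\operatorname{Im}\sqrt z\,|\cdot|}*|V|$. This gives the second bound.

**(G3)** Being a product of two solutions, $G=G_V$ satisfies $G'''=2(VG)'+2VG'-4zG'$ in distributions.

From now until the end of Section 5, fix a solution $r$ of (2.2) with $r(0)=m_0^*$, and let $q=\mathsf M(r)$. Constants may depend on this solution.

The quadratic form of $L_q+\frac14$ is $\int|\psi'-r\psi/2|^2dy$, which is strictly positive by Lemma 2.1. At $t=0$, the change of variable $dy=m_0\,dx$ identifies it with (1.2). This proves the description of the spectrum in Section 1. The negative eigenvalues of $L_{q(0)}$ are $-\beta_j^2:=\zeta_j-\frac14$. Put
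$$v(z)=\frac2{1+4z},\qquad v_j=v(-\beta_j^2)=c_j-1>2 .$$

For $z\ne-\frac14$ let
$$A=\begin{pmatrix}r/2&-1\\ z+\frac14&-r/2\end{pmatrix},\qquad B=\begin{pmatrix}-v(z)/2&v(z)p_+\\-p_-/2&v(z)/2\end{pmatrix}.$$
The entries of $A_t-B_y+[A,B]$ vanish by (2.2) and $(r\mp\partial)p_\pm=1$. So there is a $C^1$ matrix $\Phi(t,y;z)$ with
$$\Phi_y=A\Phi,\qquad\Phi_t=B\Phi,\qquad\Phi(0,0;z)=I .$$
It has determinant one, is holomorphic in $z$, and is real for real $z$. A vector solution has the form $\Psi=(\psi,\ r\psi/2-\psi')^{\mathsf T}$, where
$$-\psi''+q\psi=z\psi,\qquad\psi_t=-v(z)\big(p_+\psi'-\tfrac12p_+'\psi\big). \tag{3.1}$$
Since $B$ is bounded, square integrability of $\Psi$ at either end of the line is preserved in time. In particular, the spectrum of $L_{q(t)}$ does not depend on $t$.

**Lemma 3.1.** Let $\varphi_j(t,\cdot)$ be a real normalized eigenfunction of $L_{q(t)}$ for $-\beta_j^2$. There are $C,\gamma>0$, depending on $j$, such that
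$$|\varphi_j(t,y)|\le\exp\big(Ct^{2/3}-\gamma|y-v_jt|\big)\qquad(t\ge1).$$

*Proof.* Evolve $\varphi_j(0,\cdot)$ by (3.1), and call the result $\psi$. Then
$$\frac d{dt}\|\psi\|_2^2=2v_j\int p_+'\psi^2=2v_j\int q_t\psi^2 .$$
This vanishes by first-order perturbation theory, because the eigenvalue is constant. So $\psi=\pm\varphi_j$.

At $z=-\beta_j^2$,
$$B+v_jA=\begin{pmatrix}v_j\rho/2&v_j(p_+-1)\\(1-p_-)/2&-v_j\rho/2\end{pmatrix},$$
which is bounded in $L^2_y$ uniformly in $t$. Put $h=t^{2/3}$. By averaging, some $y_0\in[y-v_jt,\ y-v_jt+h]$ satisfies
$$\int_0^t|B+v_jA|(t',y_0+v_jt')\,dt'\le Ct/\sqrt h=Ct^{2/3}.$$
Apply Gronwall's inequality along this line, and then along a spatial segment of length at most $h$. This gives $|\Psi(t,y)|\le e^{Ct^{2/3}}|\Psi(0,y_0)|$. The exponential decay of $\Psi(0,\cdot)$ finishes the proof. ∎

## 4. Long-time limits are reflectionless

We use the following consequence of the quasi-Szegő condition of Killip and Simon [KS].

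> If $V\in L^2(0,\infty)$ is real and $M$ is its Dirichlet Weyl function, then $\log\operatorname{Im}M(E+i0)\in L^1_{\rm loc}(0,\infty)$.

**Proposition 4.1.** Suppose $t_\ell\to\infty$, $y_\ell\in\mathbb R$, and $q(t_\ell,\cdot+y_\ell)\rightharpoonup V$ in $L^2$. Then, for each $y$,
$$\arg G_V(y;E+i0)=\pi/2\quad\text{for a.e. }E>0 .$$

*Proof.* Replacing $y_\ell$ by $y_\ell+y$, we may take $y=0$. Write $G(t,y;z)=G_{q(t)}(y;z)$. A subscript $\ell$ denotes evaluation at $(t_\ell,y_\ell)$.

The argument of a Herglotz function is the Poisson integral of its boundary values, which lie in $[0,\pi]$. So by (G1), $\arg G_\ell(\cdot+i0)\to\arg G_V(0;\cdot+i0)$ weak-$*$ in $L^\infty(\mathbb R)$. We must identify this limit on $(0,\infty)$.

**Step 1: the ratio of the Weyl solutions.** For $z\in\mathbb C^+$, let $\psi_\pm$ be the solutions of (3.1) that are square integrable at $\pm\infty$ and equal $1$ at $(t,y)=(0,0)$. Then $\psi_\pm'(0,0)=\pm M_\pm$, where $M_\pm$ are the half-line Weyl functions of $q(0)$. The Wronskian is independent of $t$ and $y$, so
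$$G=-\frac{\psi_+\psi_-}{M_++M_-}.$$
By (3.1), the ratio $\Theta=\psi_+/\psi_-$ satisfies
$$\Theta_y/\Theta=-1/G,\qquad\Theta_t/\Theta=v(z)p_+/G . \tag{4.1}$$
Put
$$\vartheta=2\sqrt z\,(y-v(z)t),\qquad W=\log|\Theta e^{-i\vartheta}|,\qquad\lambda_\ell=t_\ell+|y_\ell| .$$
By (4.1), (G2) and Lemma 2.4, $W_\ell(z)/\lambda_\ell\to0$ for each $z\in\mathbb C^+$.

Let $D$ be an open disc with real centre and closure in $\{\operatorname{Re}z>0\}$. Write $D^+=D\cap\mathbb C^+$ and $I=D\cap\mathbb R$. A Herglotz function $H$ has the representation
$$H(z)=a+bz+\int\Big(z+\frac{1+z^2}{E-z}\Big)d\nu(E),\qquad|a|+b+\nu(\mathbb R)\le2|H(i)| .$$
Hence $\|H\|_{L^{3/2}(D^+)}\le C_D|H(i)|$, with respect to area measure. Apply this to $H=-1/G$, use (G2) at $z=i$, and integrate (4.1) along a path of length $\lambda_\ell$. This gives $\|W_\ell\|_{L^{3/2}(D^+)}\le C\lambda_\ell$. Together with the pointwise convergence, we obtain
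$$W_\ell/\lambda_\ell\to0\quad\text{in }L^1(D^+). \tag{4.2}$$

**Step 2: boundary values.** For a.e. $E>0$, the boundary values of $M_\pm$ are finite and have positive imaginary parts. At such points put
$$\Gamma=-\frac{\overline{M_+}+M_-}{M_++M_-},\qquad\text{so that}\qquad1-|\Gamma|^2=\frac{4\operatorname{Im}M_+\operatorname{Im}M_-}{|M_++M_-|^2}.$$
The logarithm of the modulus of a Herglotz function is locally integrable on $\mathbb R$. With [KS], this gives $\log(1-|\Gamma|)\in L^1(I)$.

Since $\Phi(t,y;E)$ is real, comparing data at $(0,0)$ gives
$$\psi_-=\frac{\overline{\psi_+}+\Gamma\psi_+}{1+\Gamma}\quad\text{for all }(t,y).$$
Also $\psi_+\neq0$, because $\operatorname{Im}(\psi_+'\overline{\psi_+})=\operatorname{Im}M_+$. With $\alpha=\psi_+/\overline{\psi_+}$ we obtain
$$\Theta=\frac{(1+\Gamma)\alpha}{1+\Gamma\alpha},\qquad G=\frac{i|\psi_+|^2}{2\operatorname{Im}M_+}(1+\Gamma\alpha). \tag{4.3}$$

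Let $F$ be an outer function in $\mathbb C^+$ with modulus $(1-|\Gamma|)/2$ on $I$ and modulus $1$ on $\mathbb R\setminus I$. Then $|F|\le1$. By (4.3), the function $f_\ell=F\Theta_\ell e^{-i\vartheta_\ell}$ satisfies $|f_\ell|\le1$ a.e. on $I$. We claim that
$$\limsup_{D^+\ni z\to E}|f_\ell(z)|\le1\quad\text{for every }E\in I. \tag{4.4}$$

Fix $\ell$. We have $\Theta=-\psi_+^2/((M_++M_-)G)$. Since $\Phi_\ell$ is bounded on $D$, we also have $|\psi_{+,\ell}|\le C_\ell|M_++i|$ on $D^+$. So $|f_\ell|\le C_\ell|H_1H_2H_3H_4|$ for four Herglotz functions $H_h$.

The function $g=\prod_h(-iH_h)^{1/8}$ has $|\arg g|\le\pi/4$. Therefore $|f_\ell|^{1/8}$ has the harmonic majorant $C_\ell\operatorname{Re}g$, and $f_\ell$ lies in the Hardy space $H^{1/8}(D^+)$. Consequently $\log|f_\ell|$ is bounded above by the integral of its boundary values against harmonic measure. This proves (4.4).

**Step 3: decay up to the real axis.** Define $U_\ell=\lambda_\ell^{-1}\log^+|f_\ell|$ on $D^+$, and $U_\ell=0$ on the rest of $D$. By (4.4), $U_\ell$ is continuous and subharmonic on $D$. On $D^+$ we have $U_\ell\le|W_\ell|/\lambda_\ell$. So (4.2) and the sub-mean inequality give
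$$\epsilon_\ell:=\sup_{D/2}U_\ell\to0,$$
where $D/2$ is the concentric disc of half the radius. Comparing $U_\ell$ with the harmonic measure of the semicircle in $(D/2)^+$ gives
$$U_\ell(z)\le C\epsilon_\ell\operatorname{Im}z\quad\text{on }(D/4)^+. \tag{4.5}$$

Pass to a subsequence along which $(y_\ell,t_\ell)/\lambda_\ell\to(a,b)\neq(0,0)$. Then $\vartheta_\ell/\lambda_\ell\to\vartheta_\infty=2\sqrt z\,(a-bv(z))$, and
$$\vartheta_\infty'(z)=z^{-1/2}\Big(a-\frac{2b(1-4z)}{(1+4z)^2}\Big)$$
has at most two positive zeros.

Suppose $E_0>0$ and $\vartheta_\infty'(E_0)>0$. Choose $D$ centred at $E_0$ and so small that $\operatorname{Re}\vartheta_\infty'\ge2\gamma>0$ on $D$. Since $\vartheta_\ell$ is real on $I$, we have $\operatorname{Im}\vartheta_\ell\ge\gamma\lambda_\ell\operatorname{Im}z$ on $D^+$ for large $\ell$. By (4.5), for large $\ell$,
$$|F\Theta_\ell|\le e^{-\gamma\lambda_\ell\operatorname{Im}z/2}\quad\text{on }(D/4)^+ .$$
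For $\chi\in C_c^1(D/4)$ and each integer $h\ge1$, Stokes' formula and dominated convergence give
$$\int_{\mathbb R}\chi\,(F\Theta_\ell)^h\,dE=2i\iint_{D^+}\bar\partial\chi\,(F\Theta_\ell)^h\to0 .$$
Thus
$$(F\Theta_\ell)^h\to0\quad\text{weak-}*\text{ in }L^\infty(\mathbb R\cap D/4). \tag{4.6}$$

**Step 4: conclusion.** On the real axis put
$$\omega_\ell=\frac{\alpha_\ell+\bar\Gamma}{1+\Gamma\alpha_\ell}=\bar\Gamma+\frac{1-|\Gamma|^2}{1+\Gamma}\,\Theta_\ell .$$
Then $|\omega_\ell|=1$ and $(1+\Gamma\alpha_\ell)(1-\Gamma\omega_\ell)=1-|\Gamma|^2$. By (4.3),
$$\arg G_\ell-\frac\pi2=\operatorname{Im}\sum_{h\ge1}\frac{(\Gamma\omega_\ell)^h}h .$$
On the subset of $\mathbb R\cap D/4$ where $|\Gamma|\le1-\delta$, the series converges uniformly, and $1/F$ and $1/(1+\Gamma)$ are bounded. There (4.6) gives $\omega_\ell^h\to\bar\Gamma^h$ weak-$*$. So the right side tends weak-$*$ to
$$\operatorname{Im}\sum_{h\ge1}\frac{|\Gamma|^{2h}}h=0 .$$
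Letting $\delta\downarrow0$ proves the proposition near $E_0$.

If $\vartheta_\infty'(E_0)<0$, interchange $\psi_+$ with $\psi_-$ and $M_+$ with $M_-$. This replaces $(\Theta,\vartheta)$ by $(1/\Theta,-\vartheta)$, and the same argument applies. The two cases cover all but at most two points of $(0,\infty)$. ∎

## 5. Proof of Theorem 1

### 5.1. The limit profiles

Let $y_j(t)$ be a point where $|\varphi_j(t,\cdot)|$ is maximal. We have
$$\beta_j^2\le\int|q|\varphi_j^2\le\|q\|_2\|\varphi_j\|_\infty ,$$
so this maximum is bounded below. Lemma 3.1 then gives
$$y_j(t)=v_jt+O(t^{2/3}). \tag{5.1}$$

**Proposition 5.1.**

(i) As $t\to\infty$, $q(t,\cdot+y_j(t))\rightharpoonup Q_{\beta_j}$.

(ii) If $t_\ell\to\infty$ and $|y_\ell-y_j(t_\ell)|\to\infty$ for every $j$, then $q(t_\ell,\cdot+y_\ell)\rightharpoonup0$.

The same translates of $r-1$ and $p_\pm-1$ converge weakly in $H^1$, hence locally uniformly. Their limits are the functions associated with $r=R_{\beta_j}$ in (i) and with $r=1$ in (ii).

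*Proof.* Let $V$ be any weak limit as in Proposition 4.1. By strong resolvent convergence, each negative eigenvalue of $L_V$ is one of the $-\beta_j^2$.

Suppose $-\beta_j^2$ is such an eigenvalue, with normalized eigenfunction $\varphi$. The rank-one spectral projections converge strongly. So, after a choice of signs,
$$\varphi_j(t_\ell,\cdot+y_\ell)\to\varphi\quad\text{in }L^2. \tag{5.2}$$
The convergence is also uniform, since these functions are bounded in $H^2$. Lemma 3.1 now forces $y_\ell/t_\ell\to v_j$. The $v_j$ are distinct, so $L_V$ has at most one negative eigenvalue.

A Herglotz function is determined up to a positive factor by its boundary argument, and $2\kappa G_V(y;-\kappa^2)\to1$ as $\kappa\to\infty$.

If $L_V$ has no negative eigenvalue, then $G_V>0$ on $(-\infty,0)$. Proposition 4.1 gives $2\kappa G_V(y;-\kappa^2)=1$, and (G3) gives $V=0$.

Suppose $L_V$ has the single eigenvalue $-\beta^2$, with normalized eigenfunction $\varphi>0$. Then $G_V$ is positive on $(-\infty,-\beta^2)$ and increases from $-\infty$ on $(-\beta^2,0)$. On the negative axis it is therefore negative exactly on an interval $(-\beta^2,\nu(y))$, with $\nu(y)\le0$. Proposition 4.1 gives
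$$2\kappa G_V(y;-\kappa^2)=\frac{\kappa^2+\nu(y)}{\kappa^2-\beta^2}=1+\frac{2\beta\varphi(y)^2}{\kappa^2-\beta^2},$$
where the second equality compares residues.

Insert this in (G3), multiply by $\kappa^2-\beta^2$, and compare coefficients of $\kappa^2$. The result is $V'=-4\beta(\varphi^2)'$. Thus $V=-4\beta\varphi^2$ and $\varphi''=\beta^2\varphi-4\beta\varphi^3$. It follows that $\varphi=\sqrt{\beta/2}\operatorname{sech}\beta(y-a)$ and $V=Q_\beta(\cdot-a)$ for some $a$.

In case (i), a subsequence of the translated eigenfunctions converges weakly in $H^2$ to a nonzero eigenfunction of $L_V$ for $-\beta_j^2$. Its modulus is maximal at $0$, so $V=Q_{\beta_j}$.

In case (ii), uniform convergence in (5.2) would keep $y_j(t_\ell)-y_\ell$ bounded. So $L_V$ has no negative eigenvalue, and $V=0$.

Finally, weak limits of the translates of $r$ and $p_\pm$ satisfy $\mathsf M(r)=V$ and $(r\mp\partial)p_\pm=1$. These equations determine them, by (2.1) and Lemma 2.1. ∎

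### 5.2. The dichotomy and uniform convergence

Take $t_\ell\to\infty$ and any points $y_\ell$. Along a subsequence, one of two things happens:

- $y_\ell-y_j(t_\ell)\to a\in\mathbb R$ for exactly one $j$, and then $r(t_\ell,y_\ell)\to R_{\beta_j}(a)$;
- $|y_\ell-y_j(t_\ell)|\to\infty$ for every $j$, and then $r(t_\ell,y_\ell)\to1$.

Hence $\inf_yr(t,y)\to\min R_{\beta_1}$, or $\inf_yr(t,y)\to1$ if $N_0=0$. Now use (2.4) and Proposition 2.3. If $c_1>9$, then $r$ eventually takes negative values, so $T<\infty$. If $T<\infty$, or if $T=\infty$ and $c_1=9$, then (A) holds.

In the remaining case $T=\infty$, all $c_j<9$, and $r$ is bounded below by a positive constant. So (A) fails. Put $x_j(t)=X(t,y_j(t))$. By (2.5) and (5.1), $x_j(t)=c_jt+O(t^{2/3})$.

Let $x_\ell=X(t_\ell,y_\ell)$. In the first of the two situations above,
$$x_\ell-x_j(t_\ell)\to\int_0^aR_{\beta_j},\qquad m(t_\ell,x_\ell)\to\mu_{c_j}\Big(\int_0^aR_{\beta_j}\Big),$$
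and $x_\ell$ moves away from all other centres. In the second, $m(t_\ell,x_\ell)\to1$ and $x_\ell$ moves away from every centre.

So every limit point of $\Delta_J(t_\ell,x_\ell)$ is either $0$ or a value of $\mu_{c_j}-1$ with $j>J$. By (2.4), $\max\mu_{c_j}$ decreases in $j$, and it tends to $1$ if $N_0=\infty$. This proves (1).

### 5.3. Strong convergence outside the radiation cone

We use a localized energy, in the spirit of Martel and Merle [MM].

Let $v>2$ differ from every $v_j$, and let $J=\#\{j:v_j>v\}$. Choose $v_0\in(2,v)$ so that $[v_0,v]$ contains no $v_j$. Let $P_{j,\pm}$ and $E_j$ be the functions $p_\pm$ and the energy $\int e$ associated with $R_{\beta_j}$. Put
$$\sigma=\rho-\sum_{j\le J}(R_{\beta_j}-1)(\cdot-y_j(t)),\qquad\pi_\pm=p_\pm-1-\sum_{j\le J}(P_{j,\pm}-1)(\cdot-y_j(t)).$$
These functions are bounded in $H^1$. Their translates by $y_j(t)$, for $j\le J$, tend weakly to $0$. By Section 5.2, $\sigma\to0$ uniformly on $\{y\ge v_0t\}$.

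Choose a smooth $\chi$ with $\chi=0$ on $(-\infty,0]$, $\chi=1$ on $[v-v_0,\infty)$, and $\chi'=\eta^2$ with $\eta\in C_c^\infty$. For $0\le t\le S$, let $\chi_S$ and $\eta_S$ denote these functions evaluated at $(y-v_0t)/S$. By (2.3),
$$\frac d{dt}\int e\chi_S=\frac1S\int(\mathcal F-v_0e)\eta_S^2 . \tag{5.3}$$
Below, $o(1)$ denotes a bounded quantity that tends to $0$ as $t\to\infty$, uniformly in $S\ge t$.

Expand $e$ and $\mathcal F$ in terms of the solitary waves and of $\sigma,\pi_\pm$.

- Mixed terms integrate to $o(1)$. This follows from the separation of the waves, the weak convergence above, and $\partial_y\eta_S=O(1/S)$.
- Terms of degree at least three in $(\sigma,\pi_\pm)$ integrate to $o(1)$, because $\sigma\to0$ uniformly on the support of $\chi_S$.
- For the $j$th wave alone, (2.3) gives $\mathcal F=v_je$.

Next, $(1\mp\partial)(p_\pm-1)=-\rho p_\pm$. Subtracting the same identity for each wave gives $(1\mp\partial)\pi_\pm=-\sigma-\sigma\pi_\pm+o(1)$ in $L^2$. With $f=\eta_S\sigma$, it follows that
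$$\eta_S\pi_\pm=-(1\mp\partial)^{-1}f+o(1)\quad\text{in }L^2 .$$
Combining these facts with (5.1), and using the unitary Fourier transform, we obtain
$$\int(\mathcal F-v_0e)\eta_S^2=\sum_{j\le J}(v_j-v_0)E_j\,\eta^2\Big(\frac{(v_j-v_0)t}S\Big)+\int\big(g(\xi)-v_0\big)(1+\xi^2)|\hat f|^2d\xi+o(1), \tag{5.4}$$
where
$$g(\xi)=\frac{2(1-\xi^2)}{(1+\xi^2)^2}\in\big[-\tfrac14,\,2\big].$$

The last integral in (5.4) is nonpositive. Integrate (5.3) over $[0,S]$ and let $S\to\infty$. Since $\int e(0,y)\chi(y/S)\,dy\to0$ and $\chi(v_j-v_0)=1$ for $j\le J$, we get
$$\int e\chi_S\Big|_{t=S}\le\sum_{j\le J}E_j+o(1).$$
The same expansion shows that the left side equals
$$\sum_{j\le J}E_j+\int(\sigma_y^2+\sigma^2)\chi_S+o(1).$$
Hence $\|\sigma(t)\|_{H^1(y>vt)}\to0$.

For $v<v_0<-\frac14$, repeat the argument with $J=0$. Take $\chi=1$ on $(-\infty,v-v_0]$, $\chi=0$ on $[0,\infty)$, and $\chi'=-\eta^2$. Here $\rho\to0$ uniformly on $\{y\le0\}$. The sign in (5.3) is reversed, and now $g-v_0>0$. We conclude that $\|\rho(t)\|_{H^1(y<vt)}\to0$.

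Finally, (2.5) shows that for large $t$ the region $\{x>ct\}$ lies in the image of $\{y>vt\}$ if $v<c-1$. Likewise $\{x<ct\}$ lies in the image of $\{y<vt\}$ if $v>c-1$. Choose $v$ close to $c-1$ and apply Lemma 2.2 along any sequence of times tending to infinity. This proves (2) and (3), and completes the proof of Theorem 1. ∎

## 6. Proof of Theorem 2

In this section $\beta=(\beta_1,\dots,\beta_N)$ denotes the parameters defining $\mathcal M$, so $\sqrt3/4>\beta_1>\dots>\beta_N>0$. For $a\in\mathbb R^N$ put
$$Q^a=-2(\log\tau_a)'',\qquad R^a=1+2\big(\log(\tau_{a+d}/\tau_a)\big)' .$$
Let $\mathcal Q_\beta$ and $\mathcal R_\beta$ be the sets of these functions, with $\mathcal Q_\emptyset=\{0\}$. We use the following classical facts [GGKM, DT, La].

**(K1)** $\mathcal Q_\beta$ is the set of reflectionless Schwartz potentials with eigenvalues $-\beta_1^2,\dots,-\beta_N^2$. A solution of $-f''+Q^af=-\kappa^2f$ is
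$$f(y,\kappa)=\frac{e^{\kappa y}}{\tau_a(y)}\sum_S\gamma_S\prod_{j\in S}(\kappa+\beta_j)\prod_{j\notin S}(\kappa-\beta_j)\;e^{-2\sum_{j\in S}\beta_j(y-a_j)} .$$

**(K2)** Let $\tilde Q\in\mathcal Q_{(\beta_2,\dots,\beta_N)}$. Let $\psi_\pm$ be positive solutions for $\tilde Q$ at energy $-\beta_1^2$, decaying at $\pm\infty$. Then $\tilde Q-2(\log(\psi_++\psi_-))''\in\mathcal Q_\beta$.

**(K3)** The KdV integrals have the form $\mathcal E_h(q)=\int((\partial^hq)^2+P_h)$. Here $P_0=0$, and $P_h$ is a polynomial in $q,\dots,\partial^{h-1}q$ whose terms have degree at least three. Bounds on $\mathcal E_0,\dots,\mathcal E_h$ give a bound on $\|q\|_{H^h}$. Each $\mathcal E_h$ is constant on $\mathcal Q_\beta$, with $\mathcal E_0=\frac{16}3\sum\beta_j^3$. The gradients satisfy
$$(\nabla\mathcal E_{h+1})'=\mathcal K\,\nabla\mathcal E_h,\qquad\mathcal K=-\partial^3+4q\partial+2q' .$$

By (K1), $R^a=2f'/f$ at $\kappa=\frac12$. Hence $\mathsf M(R^a)=Q^a$.

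### 6.1. The multisoliton family

**Lemma 6.1.** Every $R\in\mathcal R_\beta$ satisfies $0<2s-1\le R\le1$, where $s=\sqrt{1-4\beta_1^2}$. In particular, $\mathcal M=\{R^*:R\in\mathcal R_\beta\}$.

*Proof.* We use a finite form of Marchenko's representation of reflectionless potentials. Fix $y$. The function $M(\kappa)=f'(y,\kappa)/f(y,\kappa)$ is real and rational, and $M(\kappa)=\kappa+O(1/\kappa)$ at infinity. Moreover,
$$\operatorname{Im}(f'\bar f)=\begin{cases}\operatorname{Im}(\kappa^2)\int_{-\infty}^y|f|^2,&\operatorname{Re}\kappa>0,\\[2pt]-\operatorname{Im}(\kappa^2)\int_y^\infty|f|^2,&\operatorname{Re}\kappa<0 .\end{cases}$$
So $M$ is a Herglotz function, and
$$M(\kappa)=\kappa-\sum_i\frac{\sigma_i}{\kappa-\nu_i},\qquad\sigma_i>0,\ \nu_i\in\mathbb R .$$
For real $\kappa$ with $|\kappa|\ge\beta_1$, the solution $f$ is nontrivial, decays at one end, and has energy at most the ground state energy. Hence it has no zero, and so $|\nu_i|<\beta_1$.

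At $\kappa=\pm\beta_1$, $f$ is a multiple of the ground state. Thus $M(\beta_1)=M(-\beta_1)$, which says that $\sum_i\sigma_i/(\beta_1^2-\nu_i^2)=1$. With $w=\frac12-\nu_i>0$,
$$\frac{\beta_1^2-\nu_i^2}{\frac12-\nu_i}=1-w-\frac{s^2}{4w}\le1-s .$$
Therefore $R=2M(\frac12)$ lies between $1-2(1-s)$ and $1$. ∎

The next lemma is a version of the "molecular" decomposition in [KV2]. By *cluster data* we mean a partition $C_1,\dots,C_K$ of $\{1,\dots,N\}$, profiles $R_i\in\mathcal R_{\beta|C_i}$, and centres $b_i^\ell$ with $b_{i+1}^\ell-b_i^\ell\to\infty$.

**Lemma 6.2.** For any cluster data there are $a^\ell\in\mathbb R^N$ such that
$$R^{a^\ell}-1-\sum_i(R_i-1)(\cdot-b_i^\ell)\to0\quad\text{in }L^1\text{ and in every }H^n. \tag{6.1}$$
Conversely, every sequence $a^\ell$ has a subsequence satisfying (6.1) for some cluster data.

*Proof.* Suppose that $a_j^\ell-b_i^\ell\to\alpha_j$ for $j\in C_i$. Every sequence has a subsequence of this form, for a suitable partition and centres.

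Fix $i$, and let $Z=\bigcup_{i'>i}C_{i'}$. Divide $\tau_{a^\ell}(y+b_i^\ell)$ by its term with $S=Z$. In the limit, only the terms with $Z\subset S\subset Z\cup C_i$ survive. The quotient converges locally smoothly to the tau function of $\beta|C_i$ with positions
$$\alpha_j+\frac1{\beta_j}\sum_{h\in Z}\log\Big|\frac{\beta_j-\beta_h}{\beta_j+\beta_h}\Big| ,\qquad j\in C_i.$$
The same holds for $\tau_{a^\ell+d}$, with these positions shifted by $d_j$. So $R^{a^\ell}(\cdot+b_i^\ell)$ converges locally to some $R_i\in\mathcal R_{\beta|C_i}$. Any prescribed profiles can be obtained by choosing the $\alpha_j$.

The function $1-R^a$ is nonnegative and has integral $4\sum_j\beta_jd_j$. This is the sum of the integrals of the $1-R_i$. So the local convergence gives (6.1) in $L^1$.

All derivatives of $\log\tau_a$ of positive order are bounded uniformly in $a$ and $y$. The inequality $\|\partial^ng\|_2^2\le\|g\|_1\|\partial^{2n}g\|_\infty$ then gives convergence in $H^n$. It also shows that $\mathcal R_\beta$ is bounded in $1+H^n$. ∎

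**Lemma 6.3.** For positive $m_\ell\in1+H^n$,
$$\operatorname{dist}_{H^n}(m_\ell,\mathcal M)\to0\iff\operatorname{dist}_{H^n}(m_\ell^*,\mathcal R_\beta)\to0 .$$

*Proof.* It suffices to argue along subsequences. By Lemmas 6.2 and 2.2, either condition gives, along a subsequence,
$$m_\ell=1+\sum_i(R_i^*-1)(\cdot-x_i^\ell)+o(1)\ \text{ in }H^n,\qquad x_{i+1}^\ell-x_i^\ell\to\infty. \tag{6.2}$$
We show that (6.2) implies both conditions. Applying Lemma 2.2 to (6.2), and then Lemma 6.2, gives the condition on the right.

For the condition on the left, put
$$\delta_i=\int_0^\infty(R_i-1)+\int_{-\infty}^0(R_{i+1}-1),$$
and choose centres with $b_{i+1}^\ell-b_i^\ell=x_{i+1}^\ell-x_i^\ell-\delta_i$. Take $a^\ell$ as in (6.1). The $L^1$ convergence gives
$$\int_{b_i^\ell}^{b_{i+1}^\ell}R^{a^\ell}=x_{i+1}^\ell-x_i^\ell+o(1).$$
By Lemma 2.2, a translate of $(R^{a^\ell})^*$ is within $o(1)$ of $m_\ell$ in $H^n$. ∎

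### 6.2. A variational statement

**Lemma 6.4.** Let $V\in L^2$ and $\kappa>0$ satisfy $L_V+\kappa^2\ge\gamma>0$. Let $\psi_\pm$ be positive solutions at energy $-\kappa^2$ decaying at $\pm\infty$, and put $\omega_\pm=\mp\psi_\pm'/\psi_\pm$.

On sets where $\|V\|_2$, $\kappa$ and $1/\gamma$ are bounded, $\omega_++\omega_-$ has a positive lower bound, and the maps $(V,\kappa)\mapsto\omega_\pm-\kappa\in H^1$ are bounded and Lipschitz.

*Proof.* Note that $\kappa^2\ge\gamma$. The form of $L_V+\kappa^2$ is uniformly equivalent to $\|\cdot\|_{H^1}^2$. So the Green kernel is bounded, and its diagonal
$$g(y)=\sup_{f\ne0}\frac{|f(y)|^2}{\langle f,(L_V+\kappa^2)f\rangle}$$
is bounded above and below. The resolvent identity and the symmetry of the kernel give
$$|g-1/(2\kappa)|+|g'|\le Ce^{-\kappa|\cdot|}*|V| .$$
Since $\omega_\pm=(1\mp g')/(2g)$, we have $\omega_++\omega_-=1/g$, and $\omega_\pm-\kappa$ is bounded in $L^2\cap L^\infty$. The Riccati equation $\omega_\pm^2\mp\omega_\pm'=V+\kappa^2$ gives the $H^1$ bound.

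For a second pair $(\hat V,\hat\kappa)$, the difference $\delta=(\omega_\pm-\kappa)-(\hat\omega_\pm-\hat\kappa)$ satisfies
$$(\omega_\pm+\hat\omega_\pm\mp\partial)\delta=V-\hat V-(\kappa-\hat\kappa)(\omega_\pm-\kappa+\hat\omega_\pm-\hat\kappa).$$
Lemma 2.1 gives the Lipschitz bound. ∎

The next statement is an $L^2$ counterpart of the variational analysis in [KV2]. We prove it by removing eigenvalues one at a time, as in [BL].

**Proposition 6.5.** Suppose $\|q_\ell\|_2^2\to\frac{16}3\sum_{j\le N}\beta_j^3$, and the $N$ lowest eigenvalues of $L_{q_\ell}$ tend to $-\beta_1^2,\dots,-\beta_N^2$. Then $\operatorname{dist}_{L^2}(q_\ell,\mathcal Q_\beta)\to0$.

*Proof.* We use induction on $N$; the case $N=0$ is trivial. We suppress the index $\ell$.

Let $\varphi>0$ be the ground state of $L_q$, with eigenvalue $-b^2$, and put $w=-\varphi'/\varphi$. Lemma 6.4, applied to the small tails of $q$, shows that $w\mp b\in H^1(\mathbb R_\pm)$. We have $q=w^2-w'-b^2$. Put $\tilde q=q+2w'$. Then
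$$\|\tilde q\|_2^2-\|q\|_2^2=4\int w'(w^2-b^2)=-\tfrac{16}3b^3 .$$
With $\mathcal D=\partial+w$, we have $L_q+b^2=\mathcal D^*\mathcal D$ and $L_{\tilde q}+b^2=\mathcal D\mathcal D^*$, and $\ker\mathcal D^*=0$. So the spectrum of $L_{\tilde q}$ is that of $L_q$ with $-b^2$ removed. By induction, $\|\tilde q-\tilde Q\|_2\to0$ for some $\tilde Q=\tilde Q_\ell\in\mathcal Q_{(\beta_2,\dots,\beta_N)}$. For large $\ell$, Lemma 6.4 applies uniformly to $(\tilde q,b)$ and $(\tilde Q,\beta_1)$.

The function $1/\varphi$ is a positive solution for $\tilde q$ at energy $-b^2$, and it grows at both ends. So $1/\varphi=\psi_++\psi_-$ with $\psi_\pm$ as in Lemma 6.4. After translating $q$ and $\tilde Q$, we may assume $\psi_+(0)=\psi_-(0)$. Then
$$\theta:=\frac{\psi_-}{\psi_++\psi_-}=\Big(1+e^{-\int_0^y(\omega_++\omega_-)}\Big)^{-1},$$
$$w'=\theta\omega_-'-(1-\theta)\omega_+'+\theta(1-\theta)(\omega_++\omega_-)^2 .$$
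Define $\hat\theta$ and $\hat w'$ by the same formulas from $(\tilde Q,\beta_1)$. By (K2), $\tilde Q-2\hat w'\in\mathcal Q_\beta$.

By Lemma 6.4, $\theta-\hat\theta\to0$ locally uniformly. Both functions differ from $\mathbf 1_{y>0}$ by at most $e^{-c|y|}$, with $c>0$ fixed. So $\theta-\hat\theta\to0$ in $L^2\cap L^\infty$. Lemma 6.4 now gives $w'-\hat w'\to0$ in $L^2$. Hence $q-(\tilde Q-2\hat w')\to0$ in $L^2$. ∎

### 6.3. Conclusion

**Conservation of the $\mathcal E_h$.** From $p_+'=rp_+-1$ one computes $\mathcal Kp_+=-p_+'$. For smooth solutions of (2.2), (K3) and the skew-symmetry of $\mathcal K$ give
$$\frac d{dt}\mathcal E_{h+1}(q)=-\int p_+\,\mathcal K\nabla\mathcal E_h=-\int p_+'\,\nabla\mathcal E_h=-\frac d{dt}\mathcal E_h(q).$$
Since $\mathcal E_0$ is conserved, so is every $\mathcal E_h$. By continuous dependence, $\mathcal E_0,\dots,\mathcal E_{n-1}$ are conserved for solutions in $1+H^n$.

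**Proof of (a).** Take initial data with $\operatorname{dist}_{H^n}(m_\ell(0),\mathcal M)\to0$. Let $r_\ell$ be the corresponding global solutions of (2.2), and let $q_\ell=\mathsf M(r_\ell)$. By Lemma 6.3,
$$\operatorname{dist}_{H^{n-1}}(q_\ell(0),\mathcal Q_\beta)\to0 .$$
The min–max values of $L_V$ are uniformly continuous in $V$ on bounded subsets of $L^2$. So the first $N+1$ min–max values of $L_{q_\ell(0)}$ tend to
$$-\beta_1^2,\ \dots,\ -\beta_N^2,\ 0 . \tag{6.3}$$

Let $t_\ell\ge0$ be arbitrary. The spectrum and $\|q_\ell\|_2$ are conserved. Proposition 6.5 therefore gives $Q_\ell\in\mathcal Q_\beta$ such that $g_\ell:=q_\ell(t_\ell)-Q_\ell\to0$ in $L^2$.

If $h=n-1\ge1$, we raise the regularity by means of the conservation laws, as in [KV2]. By (K3), $g_\ell$ is bounded in $H^h$, so it tends to $0$ in $H^{h-1}\cap W^{h-1,\infty}$. Since $\mathcal E_h(q_\ell(t_\ell))-\mathcal E_h(Q_\ell)\to0$, we get
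$$\|\partial^hg_\ell\|_2^2+2\langle\partial^hg_\ell,\partial^hQ_\ell\rangle\to0 .$$
The inner product tends to $0$ because $\mathcal Q_\beta$ is bounded in $H^{2h}$. Thus $g_\ell\to0$ in $H^{n-1}$.

The functions $r_\ell(t_\ell)$ are bounded in $1+H^1$. They are then bounded in $1+H^n$, because $r'=2q-\frac12(r^2-1)$. By (2.1), $\operatorname{dist}_{H^n}(r_\ell(t_\ell),\mathcal R_\beta)\to0$. As the times $t_\ell$ were arbitrary,
$$\sup_{t\ge0}\operatorname{dist}_{H^n}(r_\ell(t),\mathcal R_\beta)\to0 .$$
By Lemma 6.1, for large $\ell$ the function $r_\ell$ is bounded below by a positive constant for all time. So $m_\ell$ is global and bounded, by Proposition 2.3.

Each $m_\ell(t)$ is a translate of $r_\ell(t)^*$. Lemma 6.3, applied along arbitrary times, gives $\sup_t\operatorname{dist}_{H^n}(m_\ell(t),\mathcal M)\to0$. This proves (a).

**Proof of (b).** For small $\delta$ the solution is global and bounded, so alternative (B) of Theorem 1 holds. By (6.3), after decreasing $\delta$ we have $N_0\ge N$, $|c_j-\bar c_j|<\varepsilon$ for $j\le N$, and $c_j<3+\varepsilon$ for $j>N$. Statement (2) of Theorem 1, with $c=3+\varepsilon$ and $J=N$, completes the proof. ∎
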